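\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand\Cpx{{\mathbb C}}
\newcommand\Ints{{\mathbb Z}}
\newcommand\Mcal{{\mathcal M}}
\newcommand\Ncal{{\mathcal N}}
\newcommand\Hcal{{\mathcal H}}
\newcommand\Kcal{{\mathcal K}}
\newcommand\eps{\epsilon}
\newcommand\ran{\operatorname{ran}}

\begin{document}

\title[Hyperinvariant subspaces for circular operators]{Hyperinvariant subspaces for circular operators over commutative von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every nonzero $L^\infty$-valued circular operator with absolutely continuous covariance is shown to have a nontrivial hyperinvariant subspace, and a continuous nest of them if it is injective.
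The proof rests on an estimate, valid for all covariances, for the resolvents of $T^{*n}T^n$.
An $L^\infty$-valued circular operator with singular covariance and no nontrivial hyperinvariant subspace is also constructed.
\end{abstract}


\maketitle

\section{Introduction}

In~\cite{DH04b}, Dykema and Haagerup found a one-parameter family of hyperinvariant subspaces for the quasinilpotent DT-operator, using an exact moment formula of \'Sniady~\cite{Sn03}.
That operator is circular over $B=L^\infty[0,1]$, and its covariance is Lebesgue measure on the upper triangle of the unit square.
Any other measure $\eta$ on the square whose marginals have bounded densities also determines a $B$-valued circular operator, the free analogue of a random matrix with variance profile $\eta$.
In~\cite{D05}, Dykema took up the hyperinvariant subspace problem for these operators.
He solved it for a class of measures on the upper triangle that are, roughly speaking, comparable to Lebesgue measure near the diagonal.

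The theorem of Haagerup and Schultz~\cite{HS09} applies when the Brown measure is not a point mass, so it says nothing about quasinilpotent operators.
As far as we know, the problem has otherwise remained open, even when $\eta$ has a bounded density.
It cannot be settled by a general theorem on finite von Neumann algebras, because operators without nontrivial hyperinvariant subspaces have recently been constructed, even in the hyperfinite II$_1$ factor~\cite{OAIa,OAIb}.

We solve the problem for every absolutely continuous $\eta$ and, more generally, whenever the covariance maps are compact.
A nonzero circular operator $T$ of this kind has a nontrivial hyperinvariant subspace.
If $T$ is injective, then it has an increasing family of hyperinvariant projections whose traces fill the interval $(0,1)$ (see Theorem~\ref{thm:main}).
No triangularity is assumed, and no pointwise bound on the density.
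We also show that for arbitrary $\eta$ the answer is negative (see Theorem~\ref{thm:counter}).

The method has a parallel in~\cite{DKU}.
There, Dykema and Krishnaswamy-Usha used the positivity of the moment recursion for a circular operator over a commutative algebra, and they estimated angles between invariant subspaces by bounding $2$-norms from below by the leading terms of positive expansions.
We apply this standard recursion, and a lower bound on a $2$-norm, to the resolvents $(1+tT^{*n}T^n)^{-1}$, taking one factor of $T^n$ at a time.
Each factor brings the resolvent closer to a projection, at a rate that does not depend on $\eta$.
This replaces exact moment formulas, and the hypothesis on $\eta$ is needed only afterwards, to extract a limit.
The idea of seeking hyperinvariant subspaces among limits of spectral subspaces of $T^{*n}T^n$ goes back to~\cite{DH04b,FJKP05,D05,HS09}.

Section~\ref{sec:prelim} recalls the facts we need about hyperinvariant subspaces and circular operators.
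The resolvent estimate is proved in Section~\ref{sec:powers}, and the compactness result in Section~\ref{sec:compact}.
In Section~\ref{sec:exist} we combine them to produce hyperinvariant subspaces.
Section~\ref{sec:counter} contains the counterexample.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Hyperinvariant subspaces and Brown measure}

Let $\Mcal$ be a von Neumann algebra on a Hilbert space $\Hcal$, with a faithful normal tracial state $\tau$.
We write $\|a\|_2=\tau(a^*a)^{1/2}$.
On bounded subsets of $\Mcal$, convergence in $\|\cdot\|_2$ is the same as strong operator convergence.
If $0\le a\le1$, then $\|a\|_2^2\le\tau(a)$.

A closed subspace is {\em hyperinvariant} for $T\in\Mcal$ if it is invariant under every bounded operator on $\Hcal$ that commutes with $T$.
The projection onto it is then also called hyperinvariant.
Such projections lie in the von Neumann algebra generated by $T$, and they do not depend on the faithful normal representation of that algebra~\cite{D05}.

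The Brown measure~\cite{B86} of $Z\in\Mcal$ is the probability measure $\mu_Z$ satisfying
\[
\tau(\log|Z-z|)=\int\log|\zeta-z|\,d\mu_Z(\zeta),\qquad z\in\Cpx.
\]
The following result will be used only in Corollary~\ref{cor:bT}.

\begin{thm}[\cite{HS09}]\label{thm:HS}
If $\mu_Z$ is not a point mass, then $Z$ has a nontrivial hyperinvariant subspace.
\end{thm}

\subsection{Circular operators over a commutative algebra}

Let $(\Omega,m)$ be a standard probability space and let $B=L^\infty(\Omega,m)$.
We suppose that $B$ is a unital von Neumann subalgebra of $\Mcal$ on which $\tau$ is integration against $m$.
The $\tau$-preserving conditional expectation onto a von Neumann subalgebra $\Ncal$ is denoted by $E_\Ncal$, and $E=E_B$.

Let $\eta$ be a positive measure on $\Omega\times\Omega$ whose marginals are bounded by a multiple of $m$.
It determines normal positive maps $\alpha,\beta:B\to B$ by
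\begin{equation}\label{eq:dual}
\int g\,\alpha(f)\,dm=\int g(s)f(t)\,d\eta(s,t)=\int\beta(g)\,f\,dm.
\end{equation}

\begin{defi}
An operator $T\in\Mcal$ is {\em $B$-circular with covariance $\eta$} if the only nonzero $B$-valued free cumulants of $(T,T^*)$ are
\[
E(TfT^*)=\alpha(f),\qquad E(T^*fT)=\beta(f),\qquad f\in B.
\]
\end{defi}

Such an operator exists for every $\eta$ (see~\cite{Sh99,D05}).
By the moment-cumulant formula~\cite{Sp98}, the definition amounts to the following {\em pairing rule}.
The expectation of a word in $T$ and $T^*$ with coefficients in $B$ is a sum over the noncrossing pairings that join each $T$ to a $T^*$.
A pairing is evaluated from the inside out, by replacing $TfT^*$ with $\alpha(f)$ and $T^*fT$ with $\beta(f)$.

We need two standard extensions of this rule.

\begin{prop}[\cite{Sp98,NSS02}]\label{prop:rule}
Let $T$ be $B$-circular.
\begin{enumerate}[(i)]
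\item If $T_1,T_2,\ldots$ are copies of $T$ that are $*$-free over $B$, then their joint moments are given by the pairing rule, restricted to pairings that join each $T_i$ to a $T_i^*$ with the same index.
\item If $B\subseteq\Ncal\subseteq\Mcal$ and $T$ is $*$-free from $\Ncal$ over $B$, then $E_\Ncal$ of a word with coefficients in $\Ncal$ is given by the pairing rule, with $\alpha\circ E$ and $\beta\circ E$ in place of $\alpha$ and $\beta$.
\end{enumerate}
\end{prop}

\section{Powers of $B$-valued circular operators}
\label{sec:powers}

In this section $T$ is $B$-circular and its covariance is arbitrary.
We study the operators
\[
R_{n,t}=(1+tT^{*n}T^n)^{-1},\qquad n\ge0,\quad t>0.
\]
For $0\le R\le1$, put
\[
\kappa(R)=\tau(R-R^2).
\]
This number lies in $[0,1/4]$ and vanishes exactly when $R$ is a projection.

After replacing $\Mcal$ by an amalgamated free product over $B$, we may assume that it contains copies $T_1,T_2,\ldots$ of $T$ that are $*$-free over $B$.
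Let
\[
Y_0=1,\qquad Y_n=T_n\cdots T_2T_1,\qquad \Ncal_n=W^*(B,T_1,\ldots,T_n).
\]
The first lemma is an operator-valued form of a familiar property of R-diagonal elements (cf.~\cite{HL00}).

\begin{lemma}\label{lem:copies}
The families $(T^{*n}T^n)_{n\ge0}$ and $(Y_n^*Y_n)_{n\ge0}$ have the same joint distribution with respect to $\tau$.
\end{lemma}
\begin{proof}
Read a product of operators $T^{*n}T^n$ from right to left, starting at height $0$.
Let each $T$ raise the height by one and each $T^*$ lower it by one.
Give the index $i$ to every letter that moves between heights $i-1$ and $i$.
The indexed word is the corresponding product of the operators $Y_n^*Y_n$.

In a noncrossing pairing that joins each $T$ to a $T^*$, the letters strictly between two paired letters include equally many $T$ and $T^*$.
Hence paired letters have the same index.
By Proposition~\ref{prop:rule}(i), the two expectations are sums of the same terms.
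\end{proof}

Next we integrate out a single factor.
That the result is again a resolvent is an instance of free subordination~\cite{Bi98,V00}.
We obtain it from the standard moment recursion, also used in~\cite[Lemma~5.1]{DKU}.

\begin{lemma}\label{lem:dyson}
Suppose $B\subseteq\Ncal$ and $T$ is $*$-free from $\Ncal$ over $B$.
Let $b\in\Ncal$ and $0\le y\in B$, and put
\begin{gather*}
X=y^{1/2}Tb,\qquad R=(1+X^*X)^{-1},\qquad S=E_\Ncal(R),\\
u=y\,E\big((1+XX^*)^{-1}\big),\qquad x=\alpha(E(bSb^*)).
\end{gather*}
Then
\begin{equation}\label{eq:dyson}
S=(1+b^*\beta(u)b)^{-1},\qquad u=\frac{y}{1+xy}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:rule}(ii), sorting the pairings by the partner of the first letter.
For $k\ge1$ this gives
\begin{align*}
E_\Ncal((X^*X)^k)&=\sum_{i+j=k-1}b^*\beta\big(yE((XX^*)^i)\big)b\;E_\Ncal((X^*X)^j),\\
E((XX^*)^k)&=\sum_{i+j=k-1}y\,\alpha\big(E(b(X^*X)^ib^*)\big)\,E((XX^*)^j).
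\end{align*}
Thus the functions $g(z)=E_\Ncal((1+zX^*X)^{-1})$ and $h(z)=E((1+zXX^*)^{-1})$ satisfy
\[
g=1-z\,b^*\beta(yh)b\,g,\qquad h=1-zy\,\alpha(E(bgb^*))\,h
\]
for small $|z|$.
These identities extend analytically to $\Cpx\setminus(-\infty,0)$.
At $z=1$ they give~\eqref{eq:dyson}.
\end{proof}

Since $\tau(R)=\tau(S)$ and $S=E_\Ncal(R)$, we have $\kappa(S)-\kappa(R)=\|R-S\|_2^2$.
The following lower bound for this $2$-norm is our main estimate.

\begin{lemma}\label{lem:gain}
In the situation of Lemma~\ref{lem:dyson},
\[
\kappa(R)\le\kappa(S)-\kappa(S)^2.
\]
\end{lemma}
\begin{proof}
Replace $y$ by $ty$ with $t>0$.
Then $R$, $S$, $u$ and $x$ become norm differentiable functions of $t$, and we denote their derivatives at $t=1$ by dots.
From the definitions, $\dot R=-(R-R^2)$, so $\tau(\dot S)=-\kappa(R)$.
Also from the definitions,
\[
\dot u=u-d,\qquad\text{where}\quad d=y\,E\big(XX^*(1+XX^*)^{-2}\big)\ge0.
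\]
The first equation in~\eqref{eq:dyson} gives $Sb^*\beta(u)bS=S-S^2$.
Differentiating that equation, we get
\begin{equation}\label{eq:Sdot}
\dot S=-Sb^*\beta(u-d)bS=-(S-S^2)+Sb^*\beta(d)bS.
\end{equation}
Let $h=\alpha(E(bS^2b^*))\ge0$.
By~\eqref{eq:dual}, $\tau(Sb^*\beta(f)bS)=\int fh\,dm$ for all $f\in B$.
Therefore
\begin{equation}\label{eq:kappas}
\kappa(S)=\int uh\,dm,\qquad \kappa(S)-\kappa(R)=\int d\,h\,dm.
\end{equation}

Differentiating the second equation in~\eqref{eq:dyson} gives $\dot u=(y-y^2\dot x)/(1+xy)^2$, and hence
\[
d=u^2(x+\dot x).
\]
The last term of~\eqref{eq:Sdot} is positive, so $S+\dot S\ge S^2$.
As $\alpha$ and $E$ are positive maps,
\[
x+\dot x=\alpha\big(E(b(S+\dot S)b^*)\big)\ge h.
\]
Thus $d\ge u^2h$.
Now~\eqref{eq:kappas} and the Cauchy--Schwarz inequality yield
\[
\kappa(S)-\kappa(R)\ge\int u^2h^2\,dm\ge\Big(\int uh\,dm\Big)^2=\kappa(S)^2.
\qedhere
\]
\end{proof}

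\begin{prop}\label{prop:chain}
Let $R=(1+tY_n^*Y_n)^{-1}$, where $n\ge0$ and $t>0$, and let $R_j=E_{\Ncal_j}(R)$ for $0\le j\le n$.
Then:
\begin{enumerate}[(i)]
\item $\kappa(R_j)\le1/(j+4)$ and $\|R-R_j\|_2^2\le1/(j+4)$.
\item If $j<n$, there is $0\le u\in B$ such that
\[
R_j=(1+Y_j^*\beta(u)Y_j)^{-1},\qquad u\,\alpha(E(Y_jR_jY_j^*))\le1.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Suppose $1\le j\le n$ and $R_j=(1+Y_j^*yY_j)^{-1}$ for some $0\le y\in B$.
This holds for $j=n$, with $y=t$.
Apply Lemma~\ref{lem:dyson} to $T_j$, with $\Ncal=\Ncal_{j-1}$ and $b=Y_{j-1}$.
Since $ux=xy/(1+xy)\le1$, we obtain (ii) for $j-1$.
In particular, $R_{j-1}$ again has the assumed form, so (ii) follows by downward induction.

At each step, Lemma~\ref{lem:gain} gives $\kappa(R_j)\le\kappa(R_{j-1})-\kappa(R_{j-1})^2$.
We have $\kappa(R_0)\le1/4$, the function $s-s^2$ increases on $[0,1/2]$, and $(j+2)/(j+3)^2\le1/(j+4)$.
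The first bound in (i) follows by induction on $j$.
The second follows from $\|R-R_j\|_2^2=\kappa(R_j)-\kappa(R)$.
\end{proof}

Taking $j=n$ and using Lemma~\ref{lem:copies}, we get the following.

\begin{cor}\label{cor:kappa}
For every $B$-circular operator $T$ and all $n\ge0$ and $t>0$,
\[
\kappa(R_{n,t})\le\frac1{n+4}.
\]
\end{cor}

\section{Compact covariances}
\label{sec:compact}

By Corollary~\ref{cor:kappa}, the operators $R_{n,t}$ are nearly projections when $n$ is large.
Their weak limits need not be projections, so we look for strong limits.

\begin{defi}
The covariance $\eta$ is {\em compact} if $\alpha$ and $\beta$ are compact as maps from $L^\infty(\Omega,m)$ to $L^1(\Omega,m)$.
\end{defi}

\begin{lemma}\label{lem:ac}
If $\eta$ is absolutely continuous with respect to $m\times m$, then it is compact.
\end{lemma}
\begin{proof}
An integral operator with kernel $k$ has norm at most $\|k\|_{L^1(m\times m)}$ as a map from $L^\infty$ to $L^1$.
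The density of $\eta$ is an $L^1$-limit of finite sums of functions $g(s)f(t)$, and these kernels give operators of finite rank.
\end{proof}

We will use the following elementary inequality twice.

\begin{lemma}\label{lem:trace}
If $a,h\in\Mcal$ are positive, then
\[
\|(1+a)^{-1}-(1+a+h)^{-1}\|_2^2\le\tau\big(h(1+a+h)^{-1}\big).
\]
\end{lemma}
\begin{proof}
Put $r=(1+a)^{-1}$ and $k=r^{1/2}hr^{1/2}$, so that $(1+a+h)^{-1}=r^{1/2}(1+k)^{-1}r^{1/2}$.
The difference on the left is the positive contraction $r^{1/2}k(1+k)^{-1}r^{1/2}$.
Its trace is at most $\tau(k(1+k)^{-1})=\tau(h(1+a+h)^{-1})$.
\end{proof}

The functions $u$ in Proposition~\ref{prop:chain}(ii) are not uniformly bounded, so compactness of $\beta$ does not apply to them directly.
The inequality that accompanies them makes up for this.

\begin{lemma}\label{lem:compact}
Suppose $\eta$ is compact, and fix $Y\in\Mcal$.
Let $\mathcal S(Y)$ be the set of operators
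\[
R=(1+Y^*\beta(u)Y)^{-1},\quad\text{where $0\le u\in B$ and }u\,\alpha(E(YRY^*))\le1.
\]
Then $\mathcal S(Y)$ is totally bounded for $\|\cdot\|_2$.
\end{lemma}
\begin{proof}
Let $(R_i)$ be a sequence in $\mathcal S(Y)$, with corresponding functions $u_i$.
Put $x_i=\alpha(E(YR_iY^*))$.
Then $u_ix_i\le1$, and by~\eqref{eq:dual},
\begin{equation}\label{eq:flow}
\tau(Y^*\beta(f)YR_i)=\int fx_i\,dm,\qquad f\in B.
\end{equation}
Since $\alpha$ is compact, we may pass to a subsequence such that $x_i\to x$ in $L^1$.
It suffices to prove that this subsequence of $(R_i)$ is totally bounded.

Let $G=\{x=0\}$ and $A=Y^*\beta(1_G)Y$, and let $q$ be the projection onto the kernel of $A$.
By~\eqref{eq:flow}, $\tau(AR_i)\to0$.
For every $\eps>0$ we have $1-q\le\eps^{-1}A+1_{(0,\eps)}(A)$, and therefore
\begin{equation}\label{eq:q}
\tau((1-q)R_i)\to0.
\end{equation}

Fix $\delta>0$.
Divide the complement of $G$ into the sets
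\[
F_i=\{x>0,\ x_i\ge\delta\},\qquad D_i=\{x>0,\ x_i<\delta\}.
\]
Then $\limsup_im(D_i)\le\gamma(\delta)$, where $\gamma(\delta)=m\{0<x\le2\delta\}$ tends to $0$ with $\delta$.
Write $Y^*\beta(u_i)Y=H_i+H_i'+H_i''$, where
\[
H_i=Y^*\beta(u_i1_{F_i})Y,\qquad H_i'=Y^*\beta(u_i1_G)Y,\qquad H_i''=Y^*\beta(u_i1_{D_i})Y.
\]

These three positive operators are controlled in different ways.
First, $u_i1_{F_i}\le1/\delta$, so $\|H_i\|\le C/\delta$ with $C=\|\beta\|\,\|Y\|^2$.
Since $\beta$ is compact and the $L^1$ and $L^2$ topologies agree on bounded subsets of $B$, the sequence $(H_i)$ is totally bounded for $\|\cdot\|_2$.
By the resolvent identity, so is the sequence of contractions
\[
S_i=(1+qH_iq)^{-1}q.
\]
Second, $H_i'\le\|u_i\|A$, so $qH_i'=0$.
Third, \eqref{eq:flow} gives $\tau(H_i''R_i)\le m(D_i)$.

We now compare $R_i$ with $S_i$.
For $L>0$, let
\begin{align*}
P_i&=(1+H_i+H_i'+H_i''+L(1-q))^{-1},\\
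Q_i&=(1+H_i+H_i'+L(1-q))^{-1}.
\end{align*}
Using Lemma~\ref{lem:trace} and $P_i\le R_i$, we have
\[
\|R_i-P_i\|_2^2\le L\,\tau((1-q)R_i),\qquad
\|Q_i-P_i\|_2^2\le\tau(H_i''R_i)\le m(D_i).
\]
Since $Q_i^2\le Q_i\le(1+L(1-q))^{-1}$, we have $\|(1-q)Q_i\|\le L^{-1/2}$.
Since $qH_i'=0$, we have $q(1+H_i)Q_i=q$.
Multiplying this on the left by $S_i$ gives $qQ_i+S_iH_i(1-q)Q_i=S_i$.
Hence
\[
\|Q_i-S_i\|=\|(1-S_iH_i)(1-q)Q_i\|\le(1+C/\delta)L^{-1/2}.
\]
Combine these estimates with~\eqref{eq:q}, and then let $L\to\infty$.
The result is
\[
\limsup_i\|R_i-S_i\|_2\le\gamma(\delta)^{1/2}.
\]
As $(S_i)$ is totally bounded for each $\delta$, so is $(R_i)$.
\end{proof}

\begin{prop}\label{prop:compact}
If $T$ is $B$-circular with compact covariance, then the set $\{R_{n,t}:n\ge0,\ t>0\}$ is totally bounded for $\|\cdot\|_2$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:copies}, we may consider the operators $(1+tY_n^*Y_n)^{-1}$ instead.
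Fix $j$.
By Proposition~\ref{prop:chain}, those with $n>j$ lie within distance $(j+4)^{-1/2}$ of $\mathcal S(Y_j)$, which is totally bounded by Lemma~\ref{lem:compact}.
Those with $n\le j$ lie on finitely many continuous curves, each having $\|\cdot\|_2$-limits at $t=0$ and $t=\infty$.
Since $j$ is arbitrary, the proposition follows.
\end{proof}

\section{Existence of hyperinvariant subspaces}
\label{sec:exist}

The next lemma holds for any operator $T$.
It is a version of an argument found in~\cite{DH04b,FJKP05}.

\begin{lemma}\label{lem:hyper}
If a sequence $R_i=R_{n_i,t_i}$ converges strongly to a projection $p$, then $p$ is hyperinvariant for $T$.
\end{lemma}
\begin{proof}
Let $X$ commute with $T$, let $\xi\in p\Hcal$, and put $\xi_i=R_i\xi$.
Then $\xi_i\to\xi$ and
\[
t_i\|T^{n_i}\xi_i\|^2=\langle(R_i-R_i^2)\xi,\xi\rangle\to0.
\]
Since $1-R_i\le t_iT^{*n_i}T^{n_i}$, we have
\[
\langle(1-R_i)X\xi_i,X\xi_i\rangle\le t_i\|T^{n_i}X\xi_i\|^2\le\|X\|^2\,t_i\|T^{n_i}\xi_i\|^2\to0.
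\]
The left side converges to $\|(1-p)X\xi\|^2$, so $X\xi\in p\Hcal$.
\end{proof}

\begin{thm}\label{thm:main}
Let $T$ be a $B$-circular operator whose covariance is absolutely continuous with respect to $m\times m$ or, more generally, compact.
Let $\theta_0$ be the supremum of the traces of the projections onto $\ker T^n$, $n\ge1$.
Then there is an increasing family $(p_\theta)_{\theta_0<\theta<1}$ of hyperinvariant projections for $T$ with $\tau(p_\theta)=\theta$.

In particular, if $T\ne0$ then $T$ has a nontrivial hyperinvariant subspace, and if $T$ is injective then it has a continuous nest of hyperinvariant subspaces.
\end{thm}
\begin{proof}
Suppose $\theta_0<\theta<1$ and $n\ge1$.
The function $t\mapsto\tau(R_{n,t})$ is continuous and decreases strictly from $1$ to a limit that is at most $\theta_0$.
Thus exactly one of the operators $R_{n,t}$ has trace $\theta$, and we call it $R_n^\theta$.
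If $\theta\le\theta'$, then $R_n^\theta\le R_n^{\theta'}$, so
\[
\|R_n^{\theta'}-R_n^\theta\|_2^2\le\theta'-\theta.
\]

By Lemma~\ref{lem:ac}, Proposition~\ref{prop:compact} and a diagonal argument, there is a sequence $n_i\to\infty$ such that $R_{n_i}^\theta$ converges in $\|\cdot\|_2$ for every rational $\theta\in(\theta_0,1)$.
By the last inequality, it then converges for every $\theta\in(\theta_0,1)$.
The limits $p_\theta$ increase with $\theta$ and satisfy $\tau(p_\theta)=\theta$.
They are projections by Corollary~\ref{cor:kappa}, and they are hyperinvariant by Lemma~\ref{lem:hyper}.

If $T$ is injective, then $\theta_0=0$.
If $T$ is nonzero and not injective, then $\ker T$ is a nontrivial hyperinvariant subspace.
\end{proof}

As in~\cite{DKU}, one may also add an element of $B$.

\begin{cor}\label{cor:bT}
Let $T$ be $B$-circular with compact covariance and let $b\in B$.
If $Z=b+T$ is not a scalar, then it has a nontrivial hyperinvariant subspace.
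\end{cor}
\begin{proof}
By Theorem~\ref{thm:HS}, we may assume $\mu_Z=\delta_a$ for some $a\in\Cpx$.
Fix $z\in\Cpx$ and $\eps>0$, and let $W=b-z+\lambda T$.
The function $\lambda\mapsto\tau(\log(\eps+W^*W))$ is subharmonic, since its Laplacian is
\[
4\eps\,\tau\big(T^*(\eps+WW^*)^{-1}T(\eps+W^*W)^{-1}\big)\ge0.
\]
By the pairing rule, it is constant on the circle $|\lambda|=1$.
Comparing its values at $0$ and $1$ and letting $\eps\to0$, we get
\[
\int\log|b-z|\,dm\le\tau(\log|Z-z|)=\log|z-a|.
\]
Averaging over the circle $|z-a|=r$ gives $\int\log\max(r,|b-a|)\,dm\le\log r$ for every $r>0$.
Hence $b=a$.
Then $T\ne0$, and Theorem~\ref{thm:main} applies.
\end{proof}

Theorem~\ref{thm:main} covers many operators for which neither the kernel nor the Brown measure gives any information.

\begin{example}
Let $\Omega=[0,1]$ with Lebesgue measure.
Suppose $\eta$ has a bounded density $k(s,t)$ that is positive almost everywhere on $\{s<t\}$ and zero elsewhere.
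For instance, $k(s,t)$ may be $(t-s)^a$ with $a>0$, or $e^{-1/(t-s)}$, on the triangle.
We show that $T$ is quasinilpotent and injective.

Let $T_0$ be the quasinilpotent DT-operator~\cite{DH04a,DH04b}, which corresponds to $k=1_{\{s<t\}}$.
Every term in the pairing rule is positive and increases with $\eta$, so
\[
\tau((T^{*n}T^n)^j)\le\|k\|_\infty^{nj}\,\tau((T_0^{*n}T_0^n)^j).
\]
As in~\cite[Lemma~5.3]{DKU}, this gives $\|T^n\|\le\|k\|_\infty^{n/2}\|T_0^n\|$, so $T$ is quasinilpotent.

For injectivity, put $g_r=E((1+rT^*T)^{-1})$.
As $r\to\infty$, $g_r$ decreases to the expectation $g$ of the projection onto $\ker T$.
By Lemma~\ref{lem:dyson}, $g_r=1/(1+\beta(u_r))$ with $u_r=r/(1+r\alpha(g_r))$.
Therefore
\[
\int u_r\,\alpha(g)\,dm=\int g\,(g_r^{-1}-1)\,dm\le m\{g>0\}-\int g\,dm.
\]
The left side tends to $m\{\alpha(g)>0\}$ by dominated convergence.
Since $\alpha(g)(s)=\int_s^1k(s,t)g(t)\,dt$ is positive for almost every $s$ below the essential supremum of $\{g>0\}$, this limit is at least $m\{g>0\}$.
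Hence $g=0$.

Thus each of these quasinilpotent operators has a continuous nest of hyperinvariant subspaces.
\end{example}

\section{A circular operator without hyperinvariant subspaces}
\label{sec:counter}

We now show that Theorem~\ref{thm:main} fails for general covariances.
The example is the tensor product of a field of weighted shifts with a scalar circular operator.
We owe to~\cite{OAIa} the idea of making a commutant transitive by means of intertwiners between different fibers of such a field.
The construction below is self-contained, and its intertwiners are designed to act on the circular factor as well.

\begin{lemma}\label{lem:jordan}
Given an integer $d\ge1$ and numbers $C\ge1$ and $\delta>0$, there is $\eps>0$ with the following property.
Let $I$ be a set of $d$ consecutive integers containing $0$.
Let $s_j,t_j\in\Cpx$, for $j\in I$, have modulus at most $C$, and let $w_j\in[1/C,1]$ whenever $j,j+1\in I$.
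If
\[
\Big|\sum_{j\,:\,j,j+n\in I}w_j\cdots w_{j+n-1}\,s_jt_{j+n}\Big|\le\eps,\qquad0\le n<d,
\]
then $|s_0t_0|\le\delta$.
\end{lemma}
\begin{proof}
By compactness, it suffices to show that $s_0t_0=0$ when all the sums vanish.
Suppose $s_0t_0\ne0$.
Let $i\le0$ be the least index with $s_i\ne0$, and let $i'\ge0$ be the greatest with $t_{i'}\ne0$.
The sum for $n=i'-i$ then has exactly one nonzero term, a contradiction.
\end{proof}

Let $c$ be Voiculescu's circular operator, with $\tau(c^*c)=1$, acting on $\Kcal=L^2(W^*(c))$.
Recall that $\|c\|=2$ and that $c$ and $c^*$ are injective.

\begin{lemma}\label{lem:orbits}
There are countable families $\Phi$ and $\Psi$ of two-sided sequences in $\Kcal$, and numbers $1=\Gamma_0\le\Gamma_1\le\cdots$, such that:
\begin{enumerate}[(i)]
\item $c\phi_j=\phi_{j+1}$ and $c^*\psi_{j+1}=\psi_j$ for all $\phi\in\Phi$, $\psi\in\Psi$ and $j\in\Ints$.
\item $\|\phi_j\|\le\Gamma_{|j|}$ and $\|\psi_j\|\le\Gamma_{|j|}$ for all such $\phi$, $\psi$ and $j$.
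\item Each of the sets $\{\phi_0:\phi\in\Phi\}$ and $\{\psi_0:\psi\in\Psi\}$ has dense span in $\Kcal$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi_0\in\Kcal$ and $\eps>0$.
Since $c$ has dense range, we can choose $\xi_1,\xi_2,\ldots$ with $\|c\xi_{i+1}-\xi_i\|\le\eps4^{-i-1}$.
Then the limits $\phi_j=\lim_ic^{i+j}\xi_i$ exist, $c\phi_j=\phi_{j+1}$, and $\|\phi_0-\xi_0\|\le\eps$.
The same argument applies to $c^*$.
This provides countable families satisfying (i) and (iii).

Enumerate all these sequences, and rescale the $i$th so that its terms with $|j|\le i$ have norm at most $1$.
For each $J$, the terms with $|j|\le J$ of all the sequences are then uniformly bounded, which gives (ii).
\end{proof}

We define numbers $M_k=2^k\lambda_k$ recursively, starting from $\lambda_0=1$.
For $k\ge1$, let $\eps_k$ be given by Lemma~\ref{lem:jordan} with
\[
d=2^k,\qquad C=\max(\Gamma_{2^k},e^{2M_{k-1}}),\qquad\delta=1/k.
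\]
Then choose $\lambda_k\ge\lambda_{k-1}+1$ so large that
\begin{equation}\label{eq:choice}
e^{-\lambda_k}\,\Gamma_{2^{k+2}}^2\le\min(\eps_1,\ldots,\eps_k).
\end{equation}

Let $\Omega=\Ints_2\times[1,2]^\Ints$, where $\Ints_2$ is the group of $2$-adic integers.
Give it the product $m$ of Haar measure and Lebesgue measures.
For $\omega=(z,(a_j)_j)$, put $\sigma\omega=(z+1,(a_{j+1})_j)$.
The map $\sigma$ preserves $m$ and is ergodic, being the product of an ergodic rotation and a Bernoulli shift.
We discard the null set where $z\in\Ints$.
With $\nu$ denoting the $2$-adic valuation, let
\[
w(\omega)=\exp(-M_{\nu(z)}a_0),\qquad w_j(\omega)=w(\sigma^j\omega)=\exp(-M_{\nu(z+j)}a_j).
\]

\begin{thm}\label{thm:counter}
Let $\eta$ be the image of the measure $w^2\,dm$ under $\omega\mapsto(\sigma\omega,\omega)$.
The $B$-circular operator with covariance $\eta$ is injective and quasinilpotent, and it has no nontrivial hyperinvariant subspace.
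\end{thm}
\begin{proof}
Let $U$ be the shift $e_j\mapsto e_{j+1}$ on $\ell^2(\Ints)$.
Represent the crossed product $B\rtimes_\sigma\Ints$ on $L^2(\Omega;\ell^2(\Ints))$, with $f\in B$ acting in the fiber over $\omega$ by $e_j\mapsto f(\sigma^j\omega)e_j$.
Put $T=Uw\otimes c$.
This operator acts on $\Hcal=L^2(\Omega;\ell^2(\Ints)\otimes\Kcal)$, with fibers
\[
T_\omega(e_j\otimes\xi)=w_j(\omega)\,e_{j+1}\otimes c\xi.
\]

We have $\alpha(f)=(Uw)f(Uw)^*$ and $\beta(f)=(Uw)^*f(Uw)$.
Hence every admissible pairing of a word evaluates to the same element of $B$, namely the corresponding word in $Uw$.
The trace of the corresponding word in $c$ is the number of these pairings.
Thus $T$ is $B$-circular with covariance $\eta$, and it is clearly injective.

Call $\nu(z+j)$ the {\em level} of the index $j$.
The indices of level $k$ form a residue class modulo $2^{k+1}$, so $\|(Uw)^{2^{k+1}}\|\le e^{-M_k}$.
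The spectral radius of $T$ is therefore at most $2e^{-\lambda_k/2}$ for every $k$, and $T$ is quasinilpotent.

\smallskip
{\em Operators that commute with $T$.}
Fix $N\ge3$.
For each $k$, let $r_k\in[0,2^{k+1})$ be the first nonnegative index of level $k$, and let $l_k=r_k-2^{k+1}$.
These depend only on $z$.
Let $\omega'=\pi_N(\omega)$ be obtained from $\omega$ by adding $2^{-k}$ to $a_{r_k}$ and subtracting $2^{-k}$ from $a_{l_k}$, for every $k\ge N$.
Let $\Omega_N$ be the set where all the new coordinates lie in $[1,2]$.
Then $m(\Omega_N)\ge1-2^{2-N}$, and $\pi_N$ is a measure preserving injection of $\Omega_N$ into $\Omega$.
Moreover,
\begin{equation}\label{eq:close}
\lim_{N\to\infty}\int_{\Omega_N}|h\circ\pi_N-h|\,dm=0,\qquad h\in B.
\end{equation}
Indeed, $\pi_N$ changes a given coordinate $a_j$ with probability at most $2^{-N}$.
This proves~\eqref{eq:close} when $h$ depends only on $z$ and finitely many $a_j$, and such functions are dense in $L^1$.

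For $\omega\in\Omega_N$, define positive numbers $g_j$ by $g_0=1$ and
\begin{equation}\label{eq:g}
g_{j+1}w_j(\omega)=w_j(\omega')g_j.
\end{equation}
Explicitly, $-\log g_j$ is the sum of $\lambda_k$ over those $k\ge N$ for which $r_k<j$ or $l_k\ge j$.
Consequently $I=\{j:g_j=1\}$ consists of $2^N$ consecutive integers including $0$, and
\begin{equation}\label{eq:decay}
g_j\le e^{-\lambda_N}\ \text{ if }j\notin I,\qquad
g_j\le e^{-\lambda_k}\ \text{ if }|j|\ge2^{k+1}\text{ and }k\ge N.
\end{equation}
If $j,j+1\in I$, then $j$ has level less than $N$, so $w_j(\omega')\ge e^{-2M_{N-1}}$.

Take $\phi\in\Phi$ and $\psi\in\Psi$, and define
\[
X_\omega(e_j\otimes\xi)=g_j\langle\xi,\psi_j\rangle\,e_j\otimes\phi_j.
\]
By~\eqref{eq:choice} and~\eqref{eq:decay}, these operators are bounded uniformly in $\omega$.
By~\eqref{eq:g} and Lemma~\ref{lem:orbits}(i), $T_{\omega'}X_\omega=X_\omega T_\omega$.
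For $F\in\Hcal$, set $(XF)(\omega')=X_\omega F(\omega)$ when $\omega\in\Omega_N$, and let $XF$ vanish outside $\pi_N(\Omega_N)$.
Then $X$ is a bounded operator that commutes with $T$.

\smallskip
{\em Hyperinvariant projections.}
Let $p$ be a hyperinvariant projection for $T$.
Multiplications by scalar functions of $\omega$ commute with $T$, so $p$ is given by a measurable field of projections $p_\omega$.
The unitary $V$ given by $(VF)(\omega)=(U\otimes1)F(\sigma\omega)$ also commutes with $T$, and so
\begin{equation}\label{eq:equiv}
p_\omega=(U\otimes1)\,p_{\sigma\omega}\,(U\otimes1)^*\quad\text{almost everywhere.}
\end{equation}

Since $(1-p)T^nXp=0$, we have $(1-p_{\omega'})T_{\omega'}^nX_\omega p_\omega=0$ for almost every $\omega\in\Omega_N$ and all $n\ge0$.
For such $\omega$, consider the vectors
\[
p_\omega(e_0\otimes\psi_0)=\sum_je_j\otimes\xi_j,\qquad
(1-p_{\omega'})(e_0\otimes\phi_0)=\sum_je_j\otimes\zeta_j,
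\]
which have norm at most $1$.
With $s_j=\langle\xi_j,\psi_j\rangle$ and $t_j=\langle\phi_j,\zeta_j\rangle$, we obtain
\begin{equation}\label{eq:orth}
\sum_{j\in\Ints}g_j\,w_j(\omega')\cdots w_{j+n-1}(\omega')\,s_jt_{j+n}=0,\qquad n\ge0.
\end{equation}

By~\eqref{eq:g} and $w\le1$, the coefficient of $s_jt_{j+n}$ is at most $\min(g_j,g_{j+n})$.
Suppose $j$ and $j+n$ are not both in $I$, and let $J=\max(|j|,|j+n|)$.
Let $k\ge N$ be the least integer with $J<2^{k+2}$.
Then~\eqref{eq:decay} bounds the coefficient by $e^{-\lambda_k}$.
By~\eqref{eq:choice}, the corresponding term of~\eqref{eq:orth} has modulus at most
\[
e^{-\lambda_k}\Gamma_J^2\,\|\xi_j\|\,\|\zeta_{j+n}\|\le\eps_N\|\xi_j\|\,\|\zeta_{j+n}\|.
\]
By the Cauchy--Schwarz inequality, all these terms together contribute at most $\eps_N$.
The remaining terms are those of Lemma~\ref{lem:jordan}, so $|s_0t_0|\le1/N$.

Now $s_0=h_1(\omega)$ and $t_0=h_2(\omega')$, where
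\[
h_1(\omega)=\|p_\omega(e_0\otimes\psi_0)\|^2,\qquad h_2(\omega)=\|(1-p_\omega)(e_0\otimes\phi_0)\|^2.
\]
Letting $N\to\infty$ and using~\eqref{eq:close}, we find that $h_1h_2=0$ almost everywhere.
This holds for all $\phi\in\Phi$ and $\psi\in\Psi$.
By Lemma~\ref{lem:orbits}(iii), for almost every $\omega$ the subspace $e_0\otimes\Kcal$ is contained either in $\ran p_\omega$ or in $\ker p_\omega$.

Let $\Omega'$ be the set where the first alternative holds.
Since $\ran p_\omega$ is $T_\omega$-invariant and $c$ has dense range, $e_1\otimes\Kcal\subseteq\ran p_\omega$ for almost every $\omega\in\Omega'$.
By~\eqref{eq:equiv}, this says that $\sigma\Omega'\subseteq\Omega'$ up to a null set.
By ergodicity, $m(\Omega')$ is $0$ or $1$.
Using~\eqref{eq:equiv} once more, we conclude that $p=0$ or $p=1$.
\end{proof}

\begin{rem}
The operator of Theorem~\ref{thm:counter} has many invariant projections in the finite von Neumann algebra $(B\rtimes_\sigma\Ints)\,\overline\otimes\,W^*(c)$, namely $1\otimes q$ for every $c$-invariant projection $q\in W^*(c)$.
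It also satisfies Corollary~\ref{cor:kappa}, so the only step of the proof of Theorem~\ref{thm:main} that fails for it is Proposition~\ref{prop:compact}.
On the other hand, singularity of $\eta$ is not in itself an obstruction.
For example, convolution on the circle by a singular measure whose Fourier coefficients tend to zero gives a compact covariance.
We do not have a characterization of the noncompact covariances for which hyperinvariant subspaces exist.
\end{rem}

\end{document}
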